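# Coherent energy cascades and finite-time blow-up in the anti-de Sitter resonant system

Claude

*Autonomous unpublished manuscript*

**Abstract.** Weak spherically symmetric perturbations of anti-de Sitter (AdS) space by a self-gravitating massless scalar field are described by a resonant Hamiltonian system. Bizoń, Maliborski and Rostworowski found numerically that its solutions become singular in finite time, and proposed this as a route to the instability of AdS.

We prove that this system, with its exact gravitational couplings, has finite-time blow-up in every spatial dimension $d\ge3$. It is locally well posed in the scale-critical Sobolev space, and every initial state in that space lies within distance $\varepsilon$ of one that blows up by time $C\varepsilon^{-2}$. Generic solutions are therefore unbounded. The blow-up is a stable coherent cascade: a shallower power-law spectrum forms, and phases that start out almost random become locked. These results survive randomization of all but an arbitrarily small fraction of the couplings. Our data have finite regularity, slightly above critical; blow-up from smooth data remains open.

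## 1 Introduction

The AdS instability conjecture asks whether gravity can focus an arbitrarily weak confined wave down to arbitrarily small scales. Bizoń and Rostworowski [1] observed that spherically symmetric massless scalar perturbations of amplitude $\varepsilon$ collapse after a time of order $\varepsilon^{-2}$. On that time scale, the leading-order dynamics in AdS$_{d+1}$ is the resonant system [2, 3]

$$
i\dot\alpha_n=\sum_{n+m=k+j}C_{nmkj}\,\bar\alpha_m\alpha_k\alpha_j . \tag{1.1}
$$

We label modes by their frequencies, so all indices belong to $\mathbb F=\{d,d+2,d+4,\dots\}$. The couplings are given in (2.2). The energy spectrum is $E_n=n|\alpha_n|^2$, and $H^s$ denotes the space with norm

$$
\|\alpha\|_s^2=\sum_n n^{2s}|\alpha_n|^2 .
$$

Throughout the paper,

$$
d\ge3,\qquad r=\frac{d-1}{2}.
$$

The space $H^r$ corresponds to $d/2$ derivatives of the scalar field, which is the scale-invariant regularity for the Einstein equations.

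Bizoń, Maliborski and Rostworowski [4] gave numerical and asymptotic evidence, for $d=4$, that (1.1) blows up in finite time with a power-law spectrum and aligned phases. Freivogel and Yang [5] conjectured that such coherence characterizes collapsing solutions. Other solutions appear numerically to lie in islands of stability [6]; see [7] for a review. Asymptotics of the couplings and of related integrals were obtained in [8, 9].

Rigorous results on cascades concern other equations. These include solvable systems of the form (1.1) [10, 11], quasilinear dispersive equations [12], and a quasilinear wave equation on Schwarzschild–AdS [13]. Moschidis proved the instability of AdS for null dust with an inner mirror and for massless Vlasov matter, in low-regularity topologies [14]. He has also announced a scalar field counterpart in lectures. The proofs in [14] do not involve (1.1). Biasi, Cownden, Evnin and Iturbe Jabaloyes [15] recently constructed cascades on invariant manifolds of models with mostly random couplings. They asked whether such cascades can be established for the AdS couplings, and what causes random phases to lock.

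*We prove that the AdS resonant system itself develops coherent finite-time cascades, and that blow-up occurs arbitrarily close to every initial state.* To our knowledge, no solution of this system was previously proved to blow up, or even to have an unbounded Sobolev norm.

### 1.1 Strategy

In place of an invariant manifold, we use a decomposition of the couplings. We show that $a(\theta)=\sum n^r\alpha_ne^{in\theta}$ obeys

$$
\partial_ta+v\,\partial_\theta a+\tfrac d2\,(\partial_\theta v)\,a=\text{remainder} \tag{1.2}
$$

on the frequencies $\mathbb F$. The real velocity $v$ is quadratic in $a$ and represents the gravitational time delay of radial light rays. Where $\partial_\theta v<0$, rays converge and high modes are blueshifted.

The blueshift of a mode accumulates contributions from all lower frequency bands, whereas the remainder mainly couples neighboring bands. If the critical norm is spread over very many bands, the blueshift therefore dominates and obeys a Riccati law.

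The idea of exploiting a small regularity exponent in this way comes from the work of Elgindi and Jeong and of Elgindi on fluid equations [16]. Focusing by many beams at different scales is central to [14], and position-space focusing in AdS was studied heuristically in [17]. Resonant transport operators drive the norm growth in [12]. Our main technical steps are to prove (1.2) with a uniform remainder bound, and to show that errors grow no faster than the cascade itself.

### 1.2 Results

**Part 1: Blow-up near every solution.** The system is locally well posed in $H^r$ (Proposition 3.2). For every $\alpha\in H^r$ and $\varepsilon>0$, there is a datum $\tilde\alpha$, lying in $H^s$ for some $s>r$, whose lifespan $T(\tilde\alpha)$ satisfies

$$
\|\tilde\alpha-\alpha\|_r<\varepsilon,\qquad T(\tilde\alpha)\le C_d\,\varepsilon^{-2}.
$$

The constant depends only on $d$, and the power of $\varepsilon$ is optimal. Solutions that remain bounded in $H^r$ come from a meager set of data (Theorem 5.1).

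**Part 2: Stable coherent cascades.** For small $\sigma>0$, we give explicit data whose spectrum evolves in finite time as

$$
E_n\sim n^{-(d-1)-\sigma}\quad\longrightarrow\quad E_n\sim n^{-(d-1)+\sigma(1+o(1))},
$$

in the sense of averages over frequency bands. Here $o(1)\to0$ as $\sigma\to0$. The critical norm diverges like $(T-t)^{-1/2}$. The cascade persists under arbitrary small relative changes of all mode amplitudes. It also persists, with high probability, under random noise of arbitrarily large relative size, in which case the evolution locks the phases of the high modes (Theorem 4.1).

**Part 3: Random couplings.** Parts 1 and 2 remain true when all but an arbitrarily small fraction of the AdS couplings are replaced by uniformly bounded random variables (Proposition 6.1).

### 1.3 Structure of the paper

Section 2 derives the transport form of the system, and Section 3 treats the Cauchy problem. Section 4 constructs the cascades, Section 5 proves that blow-up data are dense, and Section 6 introduces disorder. Section 7 discusses what remains open. The estimates on mode functions are proved in Appendix A.

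## 2 Transport structure of the AdS couplings

Let $\mu=\tan^{d-1}x$ and $\nu=\sin x\cos x/\mu$ on $(0,\pi/2)$. For the metric $\cos^{-2}x\,(-\mathsf A\mathsf N^2dt^2+\mathsf A^{-1}dx^2+\sin^2x\,d\Omega^2)$, the field equations are [1, 3]

$$
\dot\phi=\mathsf{AN}\,\Pi,\qquad \mu\dot\Pi=(\mu\,\mathsf{AN}\,\phi')',\qquad \Big(\frac{1-\mathsf A}{\nu}\Big)'=\mathsf A\,\mathsf M',\qquad (\log\mathsf N)'=\nu\,\mathsf M',
$$

where $\mathsf M=\int_0^x\mu(\Pi^2+\phi'^2)$. We use boundary time, $\mathsf N(\pi/2)=1$. Using proper time at the center, as in [4], multiplies $\alpha_n$ by a phase linear in $n$ and changes neither amplitudes nor lifespans.

To quadratic order, $\mathsf{AN}=1-\int_x^{\pi/2}w\,\mathsf M$, with

$$
w=-\nu'=(d-2+2\sin^2x)\cot^{2r}x .
$$

The cubic terms are therefore generated by the Hamiltonian $-\frac14\int w\,\mathsf M^2dx$. Let $e_n$ be the normal modes, with $(\mu e_n')'=-n^2\mu e_n$, $\int\mu e_n^2=1$ and $e_n(0)>0$. Define

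$$
\psi_n=\sqrt\mu\,\Big(e_n-\frac in e_n'\Big),\qquad P_{nk}=\operatorname{Re}\int_0^x\psi_n\bar\psi_k,\qquad Q_{nk}=\operatorname{Re}\int_0^x\psi_n\psi_k . \tag{2.1}
$$

On the linear solution $\phi=\sum(2n)^{-1/2}(\alpha_ne^{-int}+\text{c.c.})\,e_n$, one has

$$
\mathsf M=\sum_{n,k}\sqrt{nk}\,\Big[P_{nk}\,\bar\alpha_n\alpha_ke^{i(n-k)t}-Q_{nk}\operatorname{Re}\big(\alpha_n\alpha_ke^{-i(n+k)t}\big)\Big].
$$

We average the quartic Hamiltonian in time. The resonances $n=m+k+j$ have vanishing coefficients, by the selection rule of Craps, Evnin and Vanhoof [3]. What remains is (1.1) with

$$
C_{nmkj}=-\frac{\sqrt{nmkj}}4\int_0^{\pi/2}w\,\big(P_{nk}P_{mj}+P_{nj}P_{mk}+Q_{nm}Q_{kj}\big)\,dx . \tag{2.2}
$$

Write $\ell_n(x)=\min(1,nx)^r$ and $s_q(x)=\sin(qx)/q$, with $s_0=x$. The notation $k\sim n$ means $n/2\le k\le2n$.

**Lemma 2.1.** *Uniformly in $x$ and in the indices,*

$$
|P_{nk}|\lesssim\min\big(x,|n-k|^{-1}\big)\,\ell_n\ell_k,\qquad |Q_{nk}|\lesssim\frac{\ell_n\ell_k}{n+k}, \tag{2.3}
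$$

$$
\Big|P_{nk}-\frac4\pi s_{n-k}\Big|\lesssim\min\Big(x,\frac1{n^2\sin2x}\Big)\qquad\text{for }k\sim n . \tag{2.4}
$$

*Moreover, $\psi_n(x/n)$ converges locally uniformly on $[0,\infty)$ to a nonzero function $\Psi$.*

The proof is in Appendix A. In a resonant quartet we always write $q=n-k=j-m$. A cubic term is called *admissible* if its coefficient is $O\big(1/(|n|+m+k+j)\big)$.

**Proposition 2.2.** *In the variables $a_n=n^r\alpha_n$, the system (1.1), (2.2) reads*

$$
\dot a=\mathcal T_va+\mathcal R(a),\qquad (\mathcal T_va)_n=-i\sum_k\Big(\frac{n+k}2+rq\Big)v_q\,a_k,\qquad v_q=\sum_{j-m=q}B_{jm}\,a_j\bar a_m, \tag{2.5}
$$

*where $\mathcal R$ is admissible and $B$ is real and symmetric, with the following properties.*

**(i)** *$|B_{jm}|\lesssim(1+|j-m|)^{-1}(j+m)^{-1}$.*

**(ii)** *If $\lambda\to\infty$ and $(j,m)/\lambda\to(y,y')$, with $y,y'>0$ distinct, then $\lambda^2B_{jm}\to B_\infty(y,y')$. The limit is continuous off the diagonal, homogeneous of degree $-2$, and not identically zero.*

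*Proof.* We set

$$
B_{jm}=-\frac2\pi(jm)^{1/2-r}\int_0^{\pi/2}w\,s_{j-m}\,P_{jm}\,dx .
$$

*Two integrals.* We have $w\lesssim x^{-2r}$ and $w/\sin2x\lesssim x^{-2r-1}$. By Cauchy–Schwarz,

$$
\int_0^\infty x^{-2r}\ell_j\ell_m\,dx\lesssim(jm)^{r-1/2}. \tag{2.6}
$$

For $p>0$ with $p\ge|j-m|$, we also have

$$
\int_0^\infty x^{-2r}\min(x,1/p)^2\,\ell_j\ell_m\,dx\lesssim\frac{(jm)^{r-1/2}}{p\,(p+j+m)} . \tag{2.7}
$$

If $p\ge(j+m)/3$, this follows from (2.6). Otherwise $j\sim m$, and it follows from $x^{-2r}\ell_j\ell_m\lesssim j^{2r-2}x^{-2}$, which holds because $r\ge1$.

Taking $p=1+|j-m|$ proves (i). Since $|q|\le\min(|n|+k,\,j+m)$, property (i) implies that

$$
\frac{q^2}{|n|+k}\,B_{jm}\ \text{ is an admissible coefficient.} \tag{2.8}
$$

In particular, the part of $\mathcal T_v$ with $k\not\sim n$ is admissible.

*Removal of admissible terms.* The first two terms of (2.2) contribute equally to (1.1). Up to the factor $-\frac14$, the coefficient of $\bar a_ma_ka_j$ in $i\dot a_n$ can thus be taken to be

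$$
n^{2r}(nmkj)^{1/2-r}\int w\,(2P_{nk}P_{mj}+Q_{nm}Q_{kj})\,dx .
$$

Order the four indices as $n_1\ge n_2\ge n_3\ge n_4$. Resonance gives $n_2\ge n_1/2$. Apply (2.3), and then (2.6) to the two smallest indices. The $Q$ term is $O(1/n_1)$. The $P$ term is $O(n^{2r}n_1^{1-2r}q^{-2})$, which is $O(1/n_1)$ when $k\not\sim n$.

When $k\sim n$, replace $P_{nk}$ by $\frac4\pi s_q$. By (2.4) and $|P_{mj}|\lesssim x\ell_m\ell_j$, the error in the integral is bounded by (2.7) with $p=n$. The error in the coefficient is therefore $O(1/(n+j+m))$. We are left with $(n/k)^r\sqrt{nk}\,B_{jm}$, and

$$
(n/k)^r\sqrt{nk}=\frac{n+k}2+rq+O(q^2/n).
$$

Together with (2.8), this proves (2.5).

*The high-mode limit.* Rescale $x$ by $\lambda$. Lemma 2.1 and dominated convergence give the limit, its continuity and its homogeneity, with

$$
B_\infty(y,y')=-\frac{2(d-2)}\pi(yy')^{1/2-r}\int_0^\infty x^{-2r}s_{y-y'}P^\infty_{yy'}\,dx,\qquad P^\infty_{yy'}=\operatorname{Re}\int_0^x\Psi(yx')\overline{\Psi(y'x')}\,dx' .
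$$

Take $y'=1$ and $y\to1$. The integrand is uniformly bounded for $x\le1$, by (2.3). For $x\ge1$, the limit of (2.4) gives $sP^\infty\ge\frac4\pi s^2-C|s|/x\ge-C$. By Fatou's lemma, the lower limit of the integral is at least $\int x^{1-2r}P^\infty_{11}\,dx>0$. Hence $B_\infty\not\equiv0$. ∎

From now on we use only Proposition 2.2 and the reality and permutation symmetries of $C_{nmkj}$. Define

$$
\mathfrak c(\kappa)=-\frac i2\int_0^\infty\frac{B_\infty(1+y,y)}{\sqrt{y(1+y)}}\Big(1+\frac1y\Big)^{i\kappa}dy . \tag{2.9}
$$

The integral converges absolutely by (i). In the variable $\log(1+1/y)$, its real part is the sine transform of a nonzero integrable function on a half-line. It is therefore odd in $\kappa$ and not identically zero. **We fix $\kappa$ such that $c_*:=\operatorname{Re}\mathfrak c(\kappa)>0$.**

## 3 The Cauchy problem

An unmarked norm $\|\cdot\|$ is the $\ell^2$ norm. The *band* $z$ consists of the indices with $e^z\le1+|n|<e^{z+1}$. Following Tao [18], we call a positive function $F$ an *envelope* if $|\log F(z)-\log F(z')|\le|z-z'|/20$. We write $f\prec F$ if the norm of $f$ on each band $z$ is $O(F(z))$.

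**Lemma 3.1.** *For sequences $f_1,f_2,f_3$ on $\mathbb F$ and $n\in d+2\mathbb Z$, let*

$$
\mathcal M_n=\sum_{n+m=k+j}\frac{|f_{1,m}f_{2,k}f_{3,j}|}{|n|+m+k+j}.
$$

**(a)** *$\|\mathcal M\|\lesssim\|f_1\|\|f_2\|\|f_3\|$.*

**(b)** *Suppose that $f_i\prec F_i$ for envelopes $F_i$. If any one of the four indices is restricted to the band $z$, the resulting sequence has norm $O(F_1F_2F_3(z))$.*

**(c)** *Under the same assumption, the sum of $(1+|j-m|)\,|B_{jm}f_{1,j}f_{2,m}|$ over $j-m$ in the band $z$ is $O(F_1F_2(z))$.*

*Proof.* Pair $\mathcal M$ with a fourth sequence, and restrict the indices to bands of sizes $N_1\ge\dots\ge N_4$. Apply Cauchy–Schwarz first to the two large indices and then to each small one. This bounds the sum by the product of the four band norms times $C\sqrt{N_3N_4}/N_1\le C(N_4/N_1)^{1/2}$. Summing over bands gives (a). It also gives (b), since moving the three envelopes to the band $z$ costs at most $C(N_1/N_4)^{3/20}$.

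For (c), bands of sizes $N\ge N'$ contribute at most $CN^{-1}\min(e^z,\sqrt{NN'})$ times the two band norms. A nonzero contribution requires either $N\asymp e^z$ or $N\asymp N'\gtrsim e^z$. The two cases have the summable gains $(N'/N)^{1/2}$ and $e^z/N$. ∎

Hilbert's inequality gives

$$
\sum_q(1+|q|)\,|v_q|\lesssim\|a\|^2 . \tag{3.1}
$$

Thus $v(\theta)=\sum v_qe^{iq\theta}$ is a real $C^1$ function on $\mathbb R/\pi\mathbb Z$, and (2.5) has the form (1.2).

**Proposition 3.2.** *Each datum in $H^r$ has a unique maximal solution $\alpha\in C([0,T);H^r)$, which depends continuously on the datum. One has $T\gtrsim\|\alpha(0)\|_r^{-2}$, and $T<\infty$ implies $\int_0^T\|\alpha\|_r^2\,dt=\infty$. For $\varpi_n=\min(n/\lambda,1)^s$ with $s\ge0$ and $\lambda>0$,*

$$
\|\varpi a(t)\|\le\|\varpi a(0)\|\exp\Big(C_s\int_0^t\|a\|^2dt'\Big). \tag{3.2}
$$

*In particular, higher Sobolev regularity persists up to $T$.*

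*Proof.* *Existence.* Truncate the system to finitely many modes. After symmetrization in $n$ and $k$, the terms of $\mathcal T_v$ with $k\sim n$ contribute to $\frac d{dt}\|\varpi a\|^2$ the sum

$$
-i\sum_{k\sim n}v_q\Big[\frac{n+k}2(\varpi_n^2-\varpi_k^2)+rq\,(\varpi_n^2+\varpi_k^2)\Big]\bar a_na_k .
$$

The bracket is $O(|q|\varpi_n\varpi_k)$. All other terms are admissible, and $\varpi_n\lesssim\varpi_k+\varpi_j$. By (3.1) and Lemma 3.1(a), we get (3.2), uniformly in the truncation.

The case $s=0$ gives a uniform bound for a time $c\|a(0)\|^{-2}$. The case $s=1$, $\lambda\to\infty$, makes the tails uniformly small. Since $|\dot a_n|\lesssim n\|a\|^3$, a subsequence converges in $C_t\ell^2$ to a solution satisfying (3.2).

*Uniqueness.* Let $\Delta$ be the difference of two solutions bounded in $H^r$. Write the difference of the nonlinearities as an integral of the linearization along the segment joining them. By the symmetries of $C$, the part linear in $\Delta$ is Hermitian. Hence $\frac d{dt}\|\Delta\|^2$ is bounded by an average of $2\sum|C_{nmkj}\Delta_n\Delta_m\alpha_k\alpha_j|$, with $\alpha$ on the segment.

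By symmetry we may assume $n\ge m$ and $k\ge j$. Then $k\sim n$ and $k-m\ge|j-m|$, so Proposition 2.2 gives

$$
|C_{nmkj}|\lesssim\frac{k\,(jm)^r}{(1+|j-m|)(j+m)}\le\frac{(kj)^r}{1+|j-m|}\cdot\frac m{j+m}.
$$

Use Cauchy–Schwarz in $(n,k)$, Schur's test for $j\sim m$, and Hilbert's inequality for $j\not\sim m$. This yields

$$
\frac d{dt}\|\Delta\|^2\lesssim\|\Delta\|\,\|(\log n)\Delta_n\|\lesssim\|\Delta\|^2\log\big(2+\|\Delta\|^{-1}\big).
$$

The last step splits the sum at $n=\|\Delta\|^{-2}$. Osgood's lemma gives uniqueness and continuous dependence in $\ell^2$. The tail bound (3.2) upgrades the latter to $H^r$. Iteration gives the maximal solution and the continuation criterion. ∎

## 4 Construction of coherent cascades

Let $\alpha^0$ be any solution with data in $H^{r+2}$, and let $u$ be its velocity. Then $u\in C^2$, by Proposition 2.2(i). Given $\theta_0$, define a ray and its blueshift factor by

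$$
\dot\vartheta^0=u(\vartheta^0,t),\qquad\vartheta^0(0)=\theta_0,\qquad K(t)=\exp\Big(-\int_0^tu'(\vartheta^0,t')\,dt'\Big).
$$

Primes on functions of $\theta$ denote $\partial_\theta$. For $\alpha^0=0$, one has $K=1$.

**Theorem 4.1.** *Let $\varepsilon>0$, and suppose that a time $T_0$ within the lifespan of $\alpha^0$ satisfies*

$$
rc_*\varepsilon^2\int_0^{T_0}K^{2r}\,dt=1. \tag{4.1}
$$

*For every $M>0$ and $\delta\in(0,1)$, there exist $\eta,\sigma_0>0$ with the following property. Let $0<\sigma<\sigma_0$ and*

$$
\alpha_n(0)=\alpha^0_n(0)+\varepsilon\sqrt\sigma\;n^{-(d+\sigma)/2}\big(e^{i\kappa\log n-in\theta_0}+\xi_n+\xi_n'\big), \tag{4.2}
$$

*where the $\xi_n$ are independent, have mean zero, and satisfy $|\xi_n|\le M$. With probability at least $1-\delta$, and with certainty if $\xi=0$, the following holds for every sequence $\xi'$ with $\sup|\xi'_n|\le\eta$.*

- ***Blow-up.*** *The lifespan satisfies $|T-T_0|\le\delta$, and $\|\alpha(t)\|_r\asymp(T-t)^{-1/2}$.*

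- ***Power law and phase locking.*** *Every amplitude has a limit at $T$, of the form*
$$
\alpha_n(T)=n^{-d/2}A_*(\log n)\,\big(e^{i\Phi(\log n)-in\theta_*}+\rho_n\big),\qquad\limsup_{N\to\infty}\frac1N\sum_{N\le n<2N}|\rho_n|^2\le\delta .
$$
*Here $\theta_*$ and $\Phi$ are real, $A_*>0$, and for large arguments*
$$
\big|(\log A_*^2)'-\sigma\big|\le\delta\sigma,\qquad|\Phi'-\kappa|\le\delta .
$$

The data belong to $H^s$ for all $s<r+\sigma/2$. By Fatou's lemma, all norms with $s\ge r-(1-\delta)\sigma/2$ diverge at $T$ when $\delta$ is small. If the $\xi_n$ are uniform on the circle of radius $M\gg1$, the initial phases of the perturbation are within $O(1/M)$ of independent uniform ones. The final phases are linear in $n$ up to a logarithmic term and a small mean-square error.

*Proof.* Fix $T_1>T_0$ within the lifespan of $\alpha^0$, and work with $t<\min(T,T_1)$. It suffices to prove the conclusions for small $\delta$, with $C\delta$ in place of $\delta$.

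We will choose constants $M_1$, $\eta_1\le\delta$, $\eta\le1$ and $\sigma_0$, in this order. Constants $C$ may depend on the couplings, $\alpha^0$, $\varepsilon$, $T_1$ and $M$. Constants $C'$ may also depend on $M_1$. The symbol $o(1)$ refers to $\sigma\to0$, uniformly in time, frequency and the data.

**Step 1: The approximate solution.** Let $v$ be the velocity of the true solution, and let $\dot\vartheta=v(\vartheta,t)$ with $\vartheta(0)=\theta_0$. Fix a smooth even cutoff $0\le\chi\le1$, equal to $1$ on $[-\frac14,\frac14]$ and supported in $[-\frac12,\frac12]$. Define

$$
V(z,\theta,t)=u+\sum_q\chi(qe^{-z})(v_q-u_q)e^{iq\theta},\qquad J=-V',\qquad I(z,t)=J(z,\vartheta(t),t).
$$

Thus $I$ is the compression rate felt on the ray by waves of frequency $e^z$. We move the logarithmic frequency at this rate:

$$
\partial_tz=I(z,t),\qquad z(\zeta,0)=\zeta,\qquad A=\varepsilon\sqrt\sigma\,e^{-\sigma\zeta/2+r(z-\zeta)},\qquad W=Ae^{i\kappa\zeta}. \tag{4.3}
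$$

We use labels $\zeta\ge-L$, where $L=1+\int_0^{T_1}\|u'\|_\infty dt$. Since $J=-u'$ for $z\le0$, the curve with label $-L$ stays in $[-2L,-1]$. We regard $A$ and $W$ as functions of either $(\zeta,t)$ or $(z,t)$. At fixed $\zeta$, we have $\dot A=rIA$. At fixed $z$, we have $\partial_tW=I(rW-W_z)$.

Decompose

$$
a=b+\beta+h,\qquad b_n=n^r\alpha_n^0,\qquad\beta_n=n^{-1/2}\,W(\log n,t)\,e^{-in\vartheta}.
$$

For each label $\zeta$, we measure the error $h$ near the frequency $\lambda=e^{z(\zeta,t)}$ by

$$
f(\theta)=\sum_n\varphi(n/\lambda)\,h_ne^{in\theta},\qquad\varphi(y)=\frac{\sqrt y}{1+y}.
$$

Norms of functions are normalized $L^2$ norms over an interval of length $\pi$.

Put $\zeta_1=\sigma^{-1/4}$. For $\zeta\ge\zeta_1$ and any $\theta_1$, let $g$ be the spatial cutoff solving

$$
\partial_tg+V(z(\zeta,t),\theta,t)\,g'=0,\qquad g|_{t=0}=\chi\big(e^{\zeta/2}\operatorname{dist}(\theta,\theta_1)\big).
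$$

Finally, set

$$
X(\zeta,t)=\int_0^tA(\zeta,t')^2dt',\qquad Y(t)=\sup_{\zeta\ge-L}\frac{\|f\|}A,\qquad Z(t)=\sup_{\zeta\ge\zeta_1,\,\theta_1}\frac{\|gf\|}A .
$$

Initially $Y(0)\le C$, and $\xi'$ contributes at most $C\eta$ to $Z(0)$. For the part $f_\xi$ due to $\xi$, independence gives $\mathbb E\|f_\xi\|_{L^4}^4+\mathbb E\|\partial_\zeta f_\xi\|_{L^4}^4\le CA^4$. Hölder's inequality gives $\|gf_\xi\|\le Ce^{-\zeta/8}\|f_\xi\|_{L^4}$. Summing over unit intervals of $\zeta$, we obtain

$$
\mathbb E\sup_{\zeta\ge\zeta_1,\,\theta_1}\frac{\|gf_\xi\|^4}{A^4}\le Ce^{-\zeta_1/2}.
$$

Hence $Z(0)\le C\eta$ with probability at least $1-\delta$, once $\sigma$ is small. The rest of the proof is deterministic.

We work on a time interval on which

$$
|z_\zeta-1|+X\le\sigma^{1/3}\ \text{ for all }\zeta\ge-L,\qquad Y\le M_1,\qquad Z\le\eta_1, \tag{4.4}
$$

and we will improve all three bounds.

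**Step 2: First consequences.** By (4.3) and (4.4), $|\partial_z\log A|\le C\sigma^{1/3}$, so $A$ is an envelope. Set

$$
D=e^{-z/20},\qquad G=(1+Y)A,\qquad\mathcal E=D+G^2 .
$$

Then $b\prec D$, $\beta\prec A$ and $h\prec G$. At $z=0$, we have $G\le C'\sqrt\sigma$. By Lemma 3.1(c), the band sums of $(1+|q|)|v_q-u_q|$ are at most $CG(D+G)$. Consequently,

$$
\|v-u\|_\infty\le C'\sqrt\sigma,\qquad|J_z|+|J_{zz}|+e^{-z}|J_z'|\le CG(D+G). \tag{4.5}
$$

In particular, $\vartheta-\vartheta^0=o(1)$. For the label $-L$, this gives $z-\zeta=\log K+o(1)$. Since $\sigma^{1/3}\zeta_1\to0$, the same holds up to $\zeta_1$. Therefore

$$
A^2=\varepsilon^2\sigma K^{2r}(1+o(1))\quad(\zeta\le\zeta_1),\qquad D\le\sigma\min(1,A)\quad(\zeta\ge\zeta_1). \tag{4.6}
$$

Integrating (4.5) in $z$ and $t$ gives

$$
\int_0^t\|J(z(\zeta,t'),\cdot,t')\|_\infty\,dt'\le C+C'\int_{-L}^\zeta X\,d\zeta'\le C+o(1)|\zeta| .
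$$

The flow transporting $g$ thus distorts lengths by at most $Ce^{o(1)\zeta}$. It follows that every arc of length $\lambda^{-2/3}$ lies in a set $\{g=1\}$ when $\zeta\ge\zeta_1$. The distortion bound and the band sums also give

$$
\|g'\|_\infty\le C\lambda^{3/5},\quad\|J\|_\infty\le C\lambda^{1/10},\quad\|J'\|_\infty\le C\lambda\mathcal E,\quad\|v-V\|_\infty\le C\mathcal E/\lambda . \tag{4.7}
$$

Finally, $\partial_\zeta\log z_\zeta=\int_0^tI_{zz}z_\zeta\,dt'=o(1)$. Hence $|W_z|+|W_{zz}|\le CA$.

**Step 3: The compression produced by one band.** We claim that, for $\zeta\ge\zeta_1$,

$$
|I_z-c_*A^2|\le\delta c_*A^2,\qquad J_z\le\tfrac12c_*A^2\ \text{ whenever }\lambda\operatorname{dist}(\theta,\vartheta)\ge C_0, \tag{4.8}
$$

where $C_0$ is a fixed constant. With $\varrho(y)=-y\chi'(y)$,

$$
J_z=-i\sum_q\varrho(q/\lambda)\,q\,(v_q-u_q)\,e^{iq\theta}.
$$

Insert $a=b+\beta+h$. The terms containing $b$ are at most $C'DA=o(1)A^2$.

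Consider the terms containing only $\beta$. By (4.4), $W(z+p)/W(z)\to e^{i\kappa p}$ for bounded $p$. For $\lambda/4\le q\le\lambda/2$, put $m=qy$. The sum over $m$ becomes a Riemann sum for (2.9), dominated by $Cy^{-1/2}(1+y)^{-3/2}\max(y,1/y)^{1/10}$. Hence

$$
-iq\sum_mB_{m+q,m}\,\beta_{m+q}\bar\beta_m=\frac{\mathfrak c+o(1)}q\,A^2e^{-iq\vartheta}.
$$

These terms contribute to $J_z/A^2$ the quantity

$$
2\operatorname{Re}\Big[\mathfrak c\sum_{q=2,4,\dots}\frac{\varrho(q/\lambda)}q\,e^{iq(\theta-\vartheta)}\Big]+o(1).
$$

At $\theta=\vartheta$ this is $c_*+o(1)$, because $\int_0^\infty\varrho\,dy/y=1$. Summation by parts bounds the sum by $C/(\lambda\operatorname{dist}(\theta,\vartheta))$.

It remains to show that the terms containing $h$ are at most $\frac12\delta c_*A^2$. By the proof of Lemma 3.1(c), indices outside $[\lambda/H,H\lambda]$ contribute at most $C'H^{-1/4}A^2$. Choose $H$ large and remove these indices with a continuous cutoff.

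By Proposition 2.2(ii), the remaining kernel $\lambda\varrho(q/\lambda)qB_{jm}$ converges uniformly to a continuous, compactly supported function of $(j,m)/\lambda\in(0,\infty)^2$. Approximate that function uniformly by a finite sum of products $p(j/\lambda)\tilde p(m/\lambda)$, with $p,\tilde p\in C_c^\infty(0,3H)$. A uniform error $\epsilon$ costs at most $C'H^2\epsilon A^2$.

For each product the double sum factorizes. One factor is at most $C_{\tilde p}G$. The other, up to conjugation, is

$$
\lambda^{-1/2}\sum_jp(j/\lambda)\,h_je^{ij\theta}=\lambda^{1/2}\int_{\mathbb R}\mathsf k\big(\lambda(\theta-\theta')\big)f(\theta')\,d\theta',
$$

where $\mathsf k$ is the Schwartz function with Fourier transform $p/\varphi$. Split the integral at the arc of length $\lambda^{-2/3}$ centered at $\theta$. This bounds it by $C_p(Z+o(1))A$. Choosing $H$, then $\epsilon$, and then $\eta_1$ proves (4.8).

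**Step 4: A Riccati equation in frequency.** For $\zeta\ge\zeta_1$, (4.8) gives

$$
z_\zeta-1=\int_0^tI_zz_\zeta\,dt'=c_*(1\pm2\delta)X, \tag{4.9}
$$

where $1\pm2\delta$ stands for a quantity in $[1-2\delta,1+2\delta]$. By (4.3), $\partial_\zeta A^2=A^2\big(-\sigma+2r(z_\zeta-1)\big)$. Integrating in time and using $A^2=\partial_tX$, we find

$$
\partial_\zeta X=-\sigma X+rc_*(1\pm2\delta)X^2 . \tag{4.10}
$$

Set

$$
X_+=\frac\sigma{rc_*(1-2\delta)},\qquad X_-=\frac\sigma{rc_*(1+2\delta)} .
$$

If $X>X_+$ at some $\zeta\ge\zeta_1$, then (4.10) makes $X$ infinite at a finite label. This is impossible for $t<T$, because $I$ is bounded by (3.1). Thus

$$
X\le X_+\qquad(\zeta\ge\zeta_1). \tag{4.11}
$$

With (4.6), this gives $X\le C\sigma$ for every label. Then (4.5) gives $|z_\zeta-1|\le C'\sqrt\sigma$. The first bound in (4.4) is improved.

**Step 5: Compression is nearly maximal on the ray.** Let $z_1=z(\zeta_1,t)$. By (4.5) and (4.6), $\int_0^{z_1}\|J_z\|_\infty dz=o(1)$. Hence $J-I\le C$ for $z\le z_1$.

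For $z>z_1$, let $z_2$ be the point of $[z_1,z]$ nearest to $\log\big(C_0/\operatorname{dist}(\theta,\vartheta)\big)$. On $[z_1,z_2]$, the bound on $J_z'$ in (4.5) shows that the integral of $J_z-I_z$ is at most $C'A(z_2)^2$. On $(z_2,z)$, (4.8) gives $J_z-I_z\le-\frac14c_*A^2$. Since $A(z_2)^2\le A(z)^2+o(1)\int_{z_2}^zA^2$, we conclude that

$$
J(z,\theta,t)-I(z,t)\le C+C'A(z)^2-\frac{c_*}8\int_{z_2}^zA^2\,dz' . \tag{4.12}
$$

**Step 6: The equation for the error.** We have

$$
\dot h=\mathcal T_vh+F,\qquad F=\mathcal R(a)-\mathcal R(b)+\mathcal T_{v-u}b+(\mathcal T_v\beta-\dot\beta).
$$

We claim that $F\prec G\mathcal E$. Lemma 3.1(b) proves this for $\mathcal R(a)-\mathcal R(b)$ and for all transport terms with $k\not\sim n$. The rest of $\mathcal T_{v-u}b$ has band norms at most $Ce^{-z}\sum|v_q-u_q|\le CDG$, since $\alpha^0\in H^{r+2}$.

For the rest of $\mathcal T_v\beta$, Taylor's formula gives, when $k\sim n$,

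$$
\Big(\frac{n+k}2+rq\Big)\beta_k=n^{-1/2}e^{-ik\vartheta}\big[nW+q(rW-W_z)+O(q^2A/n)\big],
$$

with $W$ evaluated at $\log n$. On the other hand,

$$
\dot\beta_n=n^{-1/2}e^{-in\vartheta}\big[-in\,v(\vartheta)\,W+I\,(rW-W_z)\big].
$$

The leading terms cancel for $|q|\le n/4$. What remains is bounded by

$$
Cn^{-1/2}A\Big(\sum_q|v_q|\min(q^2/n,\,n)+\sum_{|q|\ge n/4}|qu_q|\Big)\le Cn^{-1/2}A\,\mathcal E,
$$

by Lemma 3.1(c). This proves the claim.

Next, put

$$
\mathsf m(y)=r+\frac{y\varphi'(y)}{\varphi(y)}=r-\frac12+\frac1{1+y}.
$$

Write $\varphi_n=\varphi(n/\lambda)$ for $n\in\mathbb F$, and $\varphi_n=0$ for the other $n\in d+2\mathbb Z$. For all such $n$ and all $k\in\mathbb F$,

$$
\varphi_n\Big(\frac{n+k}2+rq\Big)=\varphi_k\Big(\frac{n+k}2+\mathsf m(k/\lambda)\,q\Big)+O\Big(\frac{q^2(\varphi_n+\varphi_k)}{|n|+k}\Big).
$$

This is Taylor's formula when $n\in\mathbb F$ and $k\sim n$. Otherwise it is immediate from $|q|\gtrsim|n|+k$.

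On the band $z'$, the weight $\varphi$ is $O(e^{-|z'-z|/2})$. By (2.8) and Lemma 3.1(b), the last term therefore contributes $O(G\mathcal E)$ to $\dot f$ in $L^2$. So does $\varphi F$.

Let $\mathsf S$ be the Fourier multiplier $\sqrt{\mathsf m(n/\lambda)}$. Since $\dot\varphi_n=-I\,(\mathsf m(n/\lambda)-r)\varphi_n$, we obtain

$$
\dot f+vf'+\tfrac12v'f=rIf+(-v'-I)\,\mathsf S^2f+O_{L^2}(G\mathcal E).
$$

We may replace $-v'$ by $J$ on the right, since their difference involves only the coefficients $q(v_q-u_q)$ with $|q|\ge\lambda/4$. Its interactions with $k\le2|q|$ are admissible, by (2.8). Those with $k>2|q|$ are bounded, by Young's inequality, by

$$
C\sum_{z'\ge z-3}\mathcal E(z')\,e^{-(z'-z)/2}\,G(z')\le CG\mathcal E,
$$

where $z'$ runs over integers. Thus

$$
\dot f+vf'+\tfrac12v'f=rIf+(J-I)\,\mathsf S^2f+O_{L^2}(G\mathcal E). \tag{4.13}
$$

The term $rIf$ matches the growth of $A$ exactly.

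**Step 7: The energy estimate.** Extend $\mathsf m$ smoothly to $\mathbb R$, with values in $[r-\frac12,r+1]$ and equal to $r-\frac12$ for $y\le-1$. Then $\sqrt{\mathsf m}-\sqrt{r-1/2}\in H^2(\mathbb R)$, so its convolution kernel has a finite first absolute moment. Hence, for any Lipschitz function $p$ on the circle,

$$
\tfrac12\le\mathsf S^2\le r+1,\qquad\|[\mathsf S,p]\|\le C\|p'\|_\infty/\lambda . \tag{4.14}
$$

Let $\tilde g$ be $1$, $g$ or $1-g$, and put

$$
y=\frac{\|\tilde gf\|^2}{A^2},\qquad\Theta=\sup_{\operatorname{supp}\tilde g}(J-I).
$$

Pair (4.13) with $\tilde g^2f$. This is legitimate because, locally in time, $f\in L^\infty_tH^{1/2}$ and $\dot f\in L^\infty_tH^{-1/2}$. The transport terms and the time derivative of $\tilde g$ leave $\frac12\int(v-V)(\tilde g^2)'|f|^2$, which is $O(\mathcal E\|f\|^2)$ by (4.7). Commuting $\mathsf S$ with the help of (4.7) and (4.14), we also get

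$$
\operatorname{Re}\langle\tilde g^2(J-I)f,\mathsf S^2f\rangle\le\Theta\|\tilde g\mathsf Sf\|^2+C\mathcal E\|f\|^2\le\Theta\|\mathsf S\tilde gf\|^2+C\mathcal E\|f\|^2 .
$$

Since $\dot A=rIA$, it follows that

$$
\dot y\le2\Theta\,\frac{\|\mathsf S\tilde gf\|^2}{A^2}+C(1+Y)^2\mathcal E . \tag{4.15}
$$

Suppose that $\Theta\le C+C'A^2-\Lambda$ for some $\Lambda\ge0$. By (4.12), this always holds with $\Lambda=0$. Then

$$
\dot y\le(C-\Lambda)\,y+C(1+Y)^2D+C'A^2 . \tag{4.16}
$$

Take $\tilde g=1$, integrate using $X\le C\sigma$, and take the supremum over labels:

$$
Y(t)^2\le C+C\int_0^t(1+Y^2)\,dt'+C'\sigma .
$$

For small $\sigma$, Gronwall's lemma bounds $Y$ by a constant independent of $M_1$. We choose $M_1$ to be twice that constant. Taking $\tilde g=g$ and using $D\le\sigma$ gives $Z^2\le C\eta^2+C'\sigma$. Hence $Z\le\eta_1/2$ for small $\eta$ and $\sigma$.

To complete the continuity argument, note that (4.4) is a closed condition in time. On a compact time interval before $T$, the function $J$ and its $z$-derivatives are bounded by (3.1). The quantity $Y$ is bounded there by (3.2) with $s=1$. Thus $z_\zeta$ and $X$ are Lipschitz in time, uniformly in $\zeta$, and the first bound of (4.4) persists a little longer. While it holds, the derivation of (4.15) bounds $\dot y$ above by a finite constant, uniformly in $\zeta$ and $\tilde g$. The other two bounds therefore persist as well. Hence (4.4) holds for all $t<\min(T,T_1)$.

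**Step 8: Blow-up and the final spectrum.** Evaluate (4.11) at $\zeta_1$ and use (4.6):

$$
rc_*\varepsilon^2\int_0^tK^{2r}dt'\le1+C\delta .
$$

By (4.1), this forces $T\le T_0+C\delta<T_1$. The solution blows up.

Suppose that $X(\zeta,T)<X_-$ for some $\zeta\ge\zeta_1$. Then (4.10) makes $X$ decay exponentially beyond that label, uniformly for $t<T$. It follows that

$$
\int_0^T\|a\|^2dt\le C+C'\int_{-L}^\infty X(\zeta,T)\,d\zeta<\infty,
$$

contrary to Proposition 3.2. Therefore

$$
X_-\le X(\zeta,T)\le X_+\qquad\text{for all }\zeta\ge\zeta_1 . \tag{4.17}
$$

At $\zeta=\zeta_1$, this gives $T\ge T_0-C\delta$.

For the rate, let $\mathcal J=\int_{\zeta_1}^\infty A^2d\zeta$. By (4.8), $I\ge-C+\frac12c_*\int_{\zeta_1}^\zeta A^2d\zeta'$, and hence

$$
\dot{\mathcal J}\ge-C\mathcal J+\tfrac12rc_*\mathcal J^2 .
$$

Since $\mathcal J$ is finite before $T$, we get $\mathcal J\le C/(T-t)$. Thus $\|a\|^2\le C'/(T-t)$. The reverse inequality follows from the lifespan bound in Proposition 3.2.

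As $t\to T$, the quantities $\vartheta$, $z$ and $z_\zeta$ converge, locally uniformly in $\zeta$, because their time derivatives are bounded. Each $a_n$ converges too, since $a\prec D+G$ bounds $\dot a_n$. Define

$$
\theta_*=\vartheta(T),\qquad A_*(z)=A(z,T),\qquad\Phi(z)=\kappa\,\zeta(z,T),\qquad\rho_n=\frac{\sqrt n\,h_n(T)}{A_*(\log n)} .
$$

Then $\Phi'=\kappa+o(1)$. By (4.9) and (4.17),

$$
(\log A_*^2)'=\frac{-\sigma+2r(z_\zeta-1)}{z_\zeta}=\sigma\,(1+O(\delta))\qquad(\zeta\ge\zeta_1).
$$

**Step 9: Phase locking.** Let $g$ be the cutoff with $\theta_1=\theta_0$, and let $\zeta$ be large. By (4.7) and the distortion bound, the trajectory of $V$ starting at $\theta_0$ stays within $Ce^{-3\zeta/4}$ of $\vartheta$. The support of $1-g$ therefore stays at distance at least $\lambda^{-2/3}$ from $\vartheta$.

By (4.12), we may apply (4.16) to $\tilde g=1-g$ with $\Lambda=\frac18c_*\int_{0.7z}^zA^2dz'$. Moreover, (4.17) gives

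$$
\int_0^T\Lambda\,dt\ge\frac{c_*}{16}\int_{0.8\zeta}^\zeta X(\zeta',T)\,d\zeta'\longrightarrow\infty\qquad\text{as }\zeta\to\infty .
$$

The initial error away from the ray is thus damped relative to $A$. Near the ray, the error is bounded by $ZA$. Altogether,

$$
\limsup_{\zeta\to\infty}\ \limsup_{t\to T}\ \frac{\|f\|}A\le\eta_1+C'\sqrt\sigma .
$$

Since $\varphi$ is bounded below on $[1,2]$, this gives the stated bound on $\rho_n$. ∎

## 5 Cascades near arbitrary solutions

A background solution can delay the cascade by redshifting the chosen ray. It cannot redshift all rays at once, because they fill a circle of fixed length. This gives a bound on the blow-up time that does not depend on the background.

**Theorem 5.1.** *Let $d\ge3$ and $C_d=2/(rc_*)$.*

**(i)** *For every $\alpha\in H^r$ and $\varepsilon>0$, there exist $s>r$ and $\tilde\alpha\in H^s$ with $\|\tilde\alpha-\alpha\|_r<\varepsilon$ whose solution blows up by time $C_d\varepsilon^{-2}$.*

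**(ii)** *For every $R>0$, the same ball contains a datum with finitely many nonzero modes whose solution exceeds $R$ in $H^r$ before time $C_d\varepsilon^{-2}$.*

**(iii)** *The data with $\sup_{t<T}\|\alpha(t)\|_r=\infty$ form a dense $G_\delta$ subset of $H^r$.*

*Proof.* Choose $\alpha^0(0)$ with finitely many nonzero modes, within $\varepsilon/4$ of $\alpha$. Let $T_2=1/(rc_*\varepsilon^2)$. If $\alpha^0$ blows up by time $T_2$, then (i) holds.

Otherwise, $\theta_0\mapsto\vartheta^0(t)$ is a diffeomorphism of the circle for $t\le T_2$, with derivative $1/K$. The average of $1/K$ over $\theta_0$ is therefore $1$. By Jensen's inequality, the average of $K^{2r}$ is at least $1$. Hence some $\theta_0$ satisfies $\int_0^{T_2}K^{2r}dt\ge T_2$, and (4.1) holds with $T_0\le T_2$.

Apply Theorem 4.1 with $\xi=\xi'=0$ and $\delta\le T_2$. The perturbation in (4.2) has squared $H^r$ norm

$$
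\varepsilon^2\sigma\sum_{n\in\mathbb F}n^{-1-\sigma}\le\varepsilon^2/2 .
$$

This proves (i).

By continuous dependence, the data whose solution exceeds $R$ before a given time form an open set. Truncating $\tilde\alpha$ therefore gives (ii). The data whose solution exceeds $R$ at some time form an open set, which is dense by (i). Intersecting over $R\in\mathbb N$ gives (iii). ∎

Taking $\alpha=0$ and using Proposition 3.2 shows that the power $\varepsilon^{-2}$ cannot be improved. At fixed $\varepsilon$, the perturbation in (4.2) tends to zero in $H^s$ as $\sigma\to0$, for every $s<r$. Data that blow up within any prescribed positive time are therefore dense in the energy space $H^{1/2}$.

## 6 Disordered couplings

Fix $\tau>0$. Call a resonant quartet *structured* if

$$
\min(|n-k|,|n-j|)<\tau\,(n+m).
$$

At high levels $n+m$, these form a fraction $O(\tau)$ of all quartets. As before, $n_1\ge\dots\ge n_4$ are the ordered indices.

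**Proposition 6.1.** *Keep the couplings (2.2) on structured quartets. Replace all others by arbitrary real numbers that respect the permutation symmetries and satisfy*

$$
|C_{nmkj}|\lesssim(n_3n_4)^r/n_1 . \tag{6.1}
$$

*Then Proposition 3.2 and Theorems 4.1 and 5.1 hold, with the same $\kappa$ and $c_*$. This applies in particular to every realization of uniformly bounded random couplings.*

*Proof.* On the replaced quartets, the original couplings also satisfy (6.1), by (2.3) and (2.6). The modification changes the coefficient of $\bar a_ma_ka_j$ by $O\big(n^{2r}(n_1n_2)^{-r}/n_1\big)$, which is admissible. Proposition 2.2 therefore holds with the same $B$.

On these quartets, $n_3\ge n_3-n_4=\min(|n-k|,|n-j|)\ge\tau n_1$. Since $r\ge1$, bounded couplings satisfy (6.1). ∎

## 7 Discussion

**Scope.** The results show that the AdS resonant system is not globally well posed, in a class where it is locally well posed, for every $d\ge3$. They do not show that the smooth two-mode data of [4] blow up. Our data carry a power-law tail from the start, and the cascade makes it shallower. The final exponent is close to $d-1$, whereas [4] reports $E_n\sim n^{-2}$ for $d=4$. By Proposition 3.2, a spectrum that stays below $Cn^{-p}$ with $p>d-1$ cannot blow up, so our cascades lie just beyond the threshold. For smooth data we obtain only Theorem 5.1(ii): arbitrarily large growth within a fixed time.

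**Phase locking.** Theorem 4.1 gives one mechanism for the locking discussed in [15]. The structured couplings generate a flow on the circle, and the part of the wave sitting on the most compressed ray is amplified most. Concentration at one point of the circle means that the phases are nearly linear in $n$. Our proof needs a coherent seed, although it may be arbitrarily faint relative to the noise. We do not know whether the seed can be removed.

**Islands of stability.** By Theorem 5.1, no solution has an $H^r$ neighborhood of global solutions. This includes the single-mode and quasi-periodic states of [6]. Stability under smoother perturbations is not excluded.

**The Einstein equations.** All our statements concern the resonant system. Its blow-up occurs on the time scale $\varepsilon^{-2}$ found in [1], but deducing black hole formation would require control beyond the resonant approximation.

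## Appendix A. Estimates on the mode functions

*Proof of Lemma 2.1.* With $\gamma=2r/\sin2x$, the mode equation becomes

$$
\psi_n'=in\psi_n+\gamma\bar\psi_n . \tag{A.1}
$$

It implies

$$
(n-k)P_{nk}=\operatorname{Im}(\psi_n\bar\psi_k),\qquad(n+k)Q_{nk}=\operatorname{Im}(\psi_n\psi_k). \tag{A.2}
$$

For $n=d+2l$, the modes are given by Jacobi polynomials [3]:

$$
\operatorname{Re}\psi_n=\frac{2\sqrt{l!\,(l+d-1)!}}{\Gamma(l+d/2)}\,\sin^rx\,\cos^{r+1}x\;P_l^{(r-1/2,\,r+1/2)}(\cos2x).
$$

Equation (A.1) is invariant under $x\mapsto\pi/2-x$ combined with the exchange of real and imaginary parts. Hence $\operatorname{Im}\psi_n(x)=(-1)^l\operatorname{Re}\psi_n(\pi/2-x)$.

The classical bounds and asymptotics for Jacobi polynomials [19, Theorems 7.32.2 and 8.21.13] now read

$$
|\psi_n|\lesssim\ell_n,\qquad\psi_n=c_0e^{inx}+O(\gamma/n),\qquad c_0=\frac2{\sqrt\pi}\,e^{-ir\pi/2}. \tag{A.3}
$$

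The Mehler–Heine formula [19, Theorem 8.1.1] gives the limit $\Psi(x)=\sqrt{2x}\,\big(J_{r-1/2}(x)+iJ_{r+1/2}(x)\big)$, in terms of Bessel functions. The bounds (2.3) follow from (2.1), (A.2) and (A.3). It remains to prove (2.4).

*Second-order expansion.* Let $\tilde\psi=\psi_n+\gamma\bar\psi_n/(2in)$. By (A.1),

$$
(e^{-inx}\tilde\psi)'=\frac{e^{-inx}}{2in}\,\big(\gamma^2\psi_n+\gamma'\bar\psi_n\big).
$$

Insert (A.3), integrate from $\pi/4$, and integrate the oscillating term by parts. With $U=\int_{\pi/4}^x\gamma^2=O(\gamma)$, we obtain

$$
\psi_n=c_0e^{inx}\Big(\tau_n+\frac U{2in}\Big)-\frac\gamma{2in}\,\bar c_0e^{-inx}+O(\gamma^2/n^2), \tag{A.4}
$$

where $\tau_n=1+O(1/n)$ is a constant. It is real, because at $x=\pi/4$ each of $\psi_n$, $\tilde\psi$ and $c_0e^{inx}$ is a real multiple of $1+(-1)^li$.

*Normalization.* Integrating $|\psi_n|^2$ against $\sin^22x$ and using (A.4) gives $\tau_n^2+O(n^{-2})$. On the other hand, $\int|\psi_n|^2=2$ and $(|\psi_n|^2)'=2\gamma\operatorname{Re}\psi_n^2$, so

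$$
\int_0^{\pi/2}\sin^22x\,|\psi_n|^2\,dx=1+r\int_0^{\pi/2}\cos2x\,\operatorname{Re}\psi_n^2\,dx .
$$

Equation (A.1) gives

$$
2n\operatorname{Re}\psi_n^2=(\operatorname{Im}\psi_n^2)',\qquad2n\operatorname{Im}\psi_n^2=2\gamma|\psi_n|^2-(\operatorname{Re}\psi_n^2)' .
$$

Two integrations by parts show that the last integral is $O(n^{-2})$. Hence $\tau_n=1+O(n^{-2})$.

*Conclusion.* For $k\sim n$ and $\Xi=(n+k)x-r\pi$, (A.4) yields

$$
\frac\pi4\,\psi_n\bar\psi_k=e^{iqx}\Big(1+\frac{iqU}{2nk}\Big)+\frac\gamma{2i}\Big(\frac{e^{i\Xi}}k-\frac{e^{-i\Xi}}n\Big)+O(\gamma^2/n^2). \tag{A.5}
$$

For $q\ne0$, take the imaginary part at $x=\pi/4$ and use (A.2). This gives $P_{nk}-\frac4\pi s_q=O(n^{-2})$ at that point. For $q=0$ the difference vanishes there, by reflection symmetry.

Now integrate the real part of (A.5) from $\pi/4$ to $x$. The two oscillating corrections contribute $O(\gamma/n^2)$ after an integration by parts, and so does the remainder. Thus $P_{nk}-\frac4\pi s_q=O(\gamma/n^2)$. The alternative bound $O(x)$ follows from (2.3). ∎
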